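\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,titlesec}
\usepackage[margin=2.5cm]{geometry}
\setlist[enumerate]{label=\textup{(\arabic*)},noitemsep,topsep=2pt}
\titleformat{\section}[block]{\filcenter\large\bfseries}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{.5em}{}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
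\newcommand{\gm}{\mathfrak m}
\newcommand{\tr}{\mathsf t}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{center}
{\Large\bfseries PLANE CURVES AND COMPLETE INTERSECTIONS\\[2mm]
WITH PRESCRIBED $p$-DIVISIBLE GROUP}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
\textbf{Abstract.} Let $k$ be an algebraically closed field of any characteristic $p>0$. We show that every Ekedahl--Oort type and every Newton polygon whose stratum in $\cA_g$ has codimension at most $cg$ occurs for a smooth plane curve of degree $d$ and genus $g=(d-1)(d-2)/2$. Here $c>0$ is an absolute constant. More generally, one can prescribe the whole $p$-divisible group, or any truncation of it, under a bound of the same kind. This bound is optimal up to the constant. There are similar results for complete intersection curves, and for abstract curves of any genus.
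\end{quote}

\section{Introduction}

Both of the possible $p$-divisible groups of an elliptic curve occur for plane cubics. For a plane curve of higher degree, and more generally for a complete intersection curve, Moonen \cite{Mo22} has given formulas that compute the Ekedahl--Oort type from the equations. The subject of this paper is the inverse problem: which types can come out? We treat it together with the same question for Newton polygons and for $p$-divisible groups.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A general complete intersection curve is ordinary \cite{Il}. Beyond this, the problem is a well-known one even if all curves of genus $g$ are allowed; see the survey \cite{PrS}. Every $p$-rank occurs \cite{FvdG}. Degeneration to the boundary of the moduli space has produced various further types and polygons, many of them of $p$-rank close to $g$; see \cite{Pr,AP,Dr}. Pries and Ulmer \cite{PU} realize every $p$-kernel as a direct factor in a quotient of a Fermat curve, and \cite[Lemma 7.3]{ACM} is a result about direct factors for higher truncations. Those two constructions do not prescribe the complementary factor. On the other hand, some types do not occur at all \cite{Ek}.

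Plane curves of degree $d$ have genus $g=(d-1)(d-2)/2$ and about $g$ moduli. One may therefore hope that they meet all strata of $\cA_g$ up to a codimension proportional to $g$. We prove that this is so. For a $p$-divisible group or abelian variety $G$, put
\[
\gamma_N(G)=\dim\Aut\bigl(G[p^N]\bigr).
\]
This sequence is eventually constant \cite{GV}, and we write $\gamma_\infty(G)$ for its limit.

\begin{IntroThm}
Let $d\ge5$ and $g=(d-1)(d-2)/2$. Let $A$ be a principally polarized abelian variety of dimension $g$ over $k$, and let $1\le N\le\infty$. If
\[
d\ \ge\ 12\sqrt{\gamma_N(A)}+5,
\]
then there is a smooth plane curve of degree $d$ over $k$ whose Jacobian $J$ satisfies $J[p^N]\cong A[p^N]$. In particular, smooth plane curves of degree $d$ realize
\begin{enumerate}
\item every Ekedahl--Oort type of codimension at most $(d-5)^2/300$ in $\cA_g$;
\item the $p$-divisible group of every central leaf of codimension at most $(d-5)^2/300$;
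\item every symmetric Newton polygon of codimension at most $(d-5)^2/600$.
\end{enumerate}
\end{IntroThm}

Theorem~\ref{thm:main} is the general version, for curves on a surface; it covers complete intersections. Corollary~\ref{cor:Mg} treats abstract curves of arbitrary genus. The order of magnitude $\sqrt\gamma$ cannot be improved, in any characteristic (Remark~\ref{rem:sharp}). We have not tried to optimize the constants, and we make no assertion about compatibility of the isomorphism with polarizations. Strata whose codimension is much larger than $g$, such as the supersingular locus, are outside the reach of the method.

The proof goes as follows. Up to ordinary factors, a polarized Dieudonn\'e module of $a$-number $a$ is the cokernel of a Hermitian $a\times a$ matrix $R$ over the Dieudonn\'e ring. This matrix takes over the role that the Hasse--Witt triple has in \cite{Mo22}. We start with a curve whose non-ordinary part is superspecial of dimension $a$, attach a nearly supersingular elliptic curve, and smooth the node. This adds a term of rank one to $R$. The ratio between the rate of smoothing and the rate at which the elliptic curve becomes supersingular decides which coefficient of $R$ is the first to be affected. It turns out that every coefficient can be singled out in this way. So the coefficients can be adjusted one after another, at a cost of at most two elliptic curves per condition. Finally, a plane curve of degree $d$ has room for a constant times $d^2$ such elliptic curves: they appear when triple points are smoothed.

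Attaching elliptic curves is a familiar device in this subject \cite{FvdG,Pr}. We also rely on Norman's description \cite{No} of deformations by displays.

\section{Dieudonn\'e modules and Hermitian matrices}\label{sec:herm}

\subsection{}\label{ss:ring}
For a perfect $k$-algebra $B$, let $\EE_B$ be the completion of the Dieudonn\'e ring $W(B)[F,V]$ at the ideal $\gm=(F,V)$. Its elements are the series $c_0+\sum_{\ell>0}(c_\ell F^\ell+c_{-\ell}V^\ell)$ with $c_\ell\in W(B)$. Note that $p=FV\in\gm$. We drop $B$ from the notation. Square brackets denote Teichm\"uller lifts, taken entry by entry for matrices.

The ring $\EE$ has an anti-involution $*$ that fixes $W(B)$ and exchanges $F$ and $V$. We extend it to matrices by transposing, and we call $R$ \emph{Hermitian} if $R^*=R$. For $R\in\Mat_a(\EE)$ put $M(R)=\EE^a/\EE^aR$. If $D$ is invertible, then row and column operations give
\begin{equation}\label{eq:schur}
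M\begin{pmatrix}A&X\\X^*&D\end{pmatrix}\cong M(A-XD^{-1}X^*).
\end{equation}

We use covariant Dieudonn\'e modules. Over an algebraically closed field, a principally quasi-polarized $p$-divisible group is the product of an ordinary one and its \emph{local-local part}. The Dieudonn\'e module of the latter is an $\EE$-module. By the local-local part of a smooth curve we mean that of its Jacobian.

\begin{lemma}\label{lem:pres}
Let $G$ be a principally quasi-polarized local-local $p$-divisible group over $k$, of $a$-number $a$. Its Dieudonn\'e module $M$ is isomorphic to $M(R)$ for a Hermitian matrix $R\in\Mat_a(\gm)$.
\end{lemma}

\begin{proof}
Let $n=\dim G$, and let $b$ be the alternating form on $M$, so that $b(Fx,y)=b(x,Vy)^\sigma$. Choose a Lagrangian summand of $M$ whose reduction modulo $p$ is complementary to the images of both $F$ and $V$. Let $e$ be a basis of it, written as a column. Then $(e,Ve)$ is a basis of $M$, and $Ve$ also spans a Lagrangian. Hence $C=(b(e_i,Ve_j))$ is invertible.

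Write $F(C^{-1}e)=Te+T'Ve$. Pairing with $e$ gives $T'=-(C^{\tr})^{-1}$. The isotropy of $F(C^{-1}e)$ then gives $T=T^\tr$. So $e$ is killed by the Hermitian matrix
\[
R'=FC^{-1}+(C^\tr)^{-1}V-T.
\]
The relations $R'e=0$ alone imply that the $W(k)$-span of $e$ and $Ve$ is stable under $F$ and $V$. Hence they present $M$ over $W(k)[F,V]$, and also over its completion $\EE$.

The corank of $T$ modulo $p$ is $\dim M/\gm M=a$. After replacing $R'$ by $hR'h^\tr$ for some $h\in\mathrm{GL}_n(W(k))$, we may assume that $T\equiv\diag(0_a,T'')$ modulo $p$, with $T''$ invertible. Now apply \eqref{eq:schur}.
\end{proof}

\subsection{}\label{ss:orbit}
Until the end of Section~\ref{sec:tails} we fix $G\ne0$ and $R$ as in the lemma, and an integer $N\ge1$. Put $n=\dim G$, $M_N=M/p^NM$ and $\gamma=\gamma_N(G)$. Dimensions will be those of perfect schemes, with the Teichm\"uller digits of Witt vectors as coordinates. The number $\gamma$ is the dimension of $\Aut(M_N)$, see \cite{GV}, and hence of $\mathrm{End}(M_N)=\Ker(R\colon M_N^a\to M_N^a)$. The cokernel of this map surjects onto $(M/\gm M)^a$, so
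\begin{equation}\label{eq:a2}
\gamma\ge a^2.
\end{equation}

Choose $r$ with $\gm^{r-1}M_N=0$ and put $\DD=\EE/(p^N,\gm^r)$. Let $\cH$ be the space of Hermitian $a\times a$ matrices over $\DD$; it is a perfect affine space. The unipotent group $\cU=1+\Mat_a(\gm\DD)$ acts on it by $H\mapsto UHU^*$. Let $O\subset\cH$ be the orbit of $R$.

Suppose that $R'$ is a Hermitian matrix over $\EE_K$, with $K\supset k$ algebraically closed, whose image in $\cH$ lies in $O$. Then
\begin{equation}\label{eq:determ}
M(R')/p^N\cong W(K)\otimes M_N.
\end{equation}
Indeed, we may assume that $R'\equiv R$ modulo $(p^N,\gm^r)$. Over $\EE_K/p^N$ the row module $L$ of $R$ contains all vectors with entries in $\gm^{r-1}$. So the rows of $R'$ differ from those of $R$ by elements of $\gm L$, and they generate $L$ by Nakayama's lemma.

\begin{proposition}\label{prop:codim}
The codimension of $O$ in $\cH$ is at most $a(a+1)/2+3\gamma$.
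\end{proposition}

\begin{proof}
We first show that $R\cH R$ has codimension at most $2anN$ in $\cH$. Filtering by powers of $p$, it suffices to get the bound $2an$ for Hermitian matrices over $\EE/p$. By setting $V=0$ we identify these with a subgroup $\cH'$ of finite codimension in $\Mat_a(k\{\!\{F\}\!\})$, where $k\{\!\{F\}\!\}$ is the skew power series ring. The image $R_+$ of $R$ has cokernel $M/VM$, of dimension $n$. By the elementary divisor theorem, $H\mapsto R_+HR_+$ is injective on $\Mat_a(k\{\!\{F\}\!\})$, with cokernel of dimension $2an$. The same then holds on the stable subgroup $\cH'$.

The subgroup $\cU'=1+R\Mat_a(\DD)$ has codimension $2anN-a^2$ in $\cU$, because $*$ identifies $\Mat_a(\DD)/R\Mat_a(\DD)$ with $M_N^a$. The constant terms on the diagonal of $R$ lie in $pW(k)\subset2W(k)$. So we can write $R=R_1+R_1^*$. For $U=1+RY$ we then have
\[
URU^*=R+R(Y'+Y'^*)R,\qquad Y'=Y+YR_1Y^*.
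\]
By successive approximation, $Y\mapsto Y'$ is a bijection of $\Mat_a(\gm\DD)$. The matrices $Y'+Y'^*$ so obtained form a subgroup of codimension at most $a(a+1)/2+a$ in $\cH$. (The last term accounts for $pW(k)/2pW(k)$ on the diagonal.) Hence the $\cU'$-orbit of $R$ has codimension at most $2anN+a(a+1)/2+a$.

Let $\Sigma\subset\cU$ be the stabilizer of $R$. It acts on $M_N=\DD^a/\DD^aR$ by $x\mapsto xU^*$, and the kernel of this action is $\Sigma\cap\cU'$. Thus $\dim\Sigma\le\dim(\Sigma\cap\cU')+\gamma$. It follows that $\dim O$ exceeds the dimension of the $\cU'$-orbit by at least $2anN-a^2-\gamma$. So $O$ has codimension at most $a(a+1)/2+a+a^2+\gamma$, and \eqref{eq:a2} finishes the proof.
\end{proof}

\subsection{}\label{ss:levels}
We say that the monomials $p^jF^\ell$ and $p^jV^\ell$ have \emph{level} $(j,\ell)$. Only the levels with $j<N$ and $2j+\ell<r$ occur in $\DD$. Order them lexicographically, comparing $j$ first:
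\[
(0,0)=\lambda_0<\lambda_1<\dots<\lambda_t.
\]
Multiplication by $F$ or $V$, on either side, strictly raises the level. Let $\DD_i$ be the quotient of $\DD$ by the ideal spanned by the monomials of level $>\lambda_i$. Let $\cH_i$ be the corresponding quotient of $\cH$, and let $O_i\subset\cH_i$ be the image of $O$.

Let $L_i$ be the kernel of $\cH_i\to\cH_{i-1}$, and write $\lambda_i=(j,\ell)$. If $\ell>0$, then $L_i=\Mat_a(k)$, where $Z$ stands for the sum of $[Z]p^jF^\ell$ and its adjoint. If $\ell=0$, then $L_i$ is the space $\Sym_a(k)$ of symmetric matrices, where $Z$ stands for $[Z]p^j$.

The group $\cU$ acts trivially on $L_i$. So the stabilizer of a point of $O_{i-1}$ acts by translations on the fibre of $\cH_i$ over that point. It follows that the fibres of $O_i\to O_{i-1}$ are cosets of one closed subgroup $L_i'\subset L_i$, which need not be a linear subspace. Let $c_i$ be its codimension. Since $O_0=\{0\}$, we have $c_0=a(a+1)/2$, and Proposition~\ref{prop:codim} says that
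\begin{equation}\label{eq:sumc}
c_1+\dots+c_t\le3\gamma.
\end{equation}
As an orbit of a unipotent group, $O_i$ is closed in $\cH_i$. Locally it is the zero set of $c_0+\dots+c_i$ functions: this holds at its general point, and hence everywhere by homogeneity.

\section{Deformations of nodal curves}\label{sec:nodal}

\subsection{}\label{ss:T}
Let $\Lambda$ be a formal power series ring over $k$. Let $\cX\to\Spec\Lambda$ be a projective family of connected nodal curves with smooth generic fibre. Assume that each component of the special fibre $X$ is smooth and has superspecial local-local part, possibly zero. Let $b$ be the sum of the dimensions of these parts. At a node $\nu$ of $X$ the family has an equation $xy=s_\nu$ with $s_\nu\in\Lambda$. We say that a tangent vector of $\Spec\Lambda$ \emph{smooths} $\nu$ if $ds_\nu$ does not vanish on it.

Consider the Raynaud extension of $\Pic^0(\cX)$. Its abelian part is a principally polarized deformation of the product of the Jacobians of the components. At every point of $\Spec\Lambda$ where the curve is smooth, this abelian part has the same local-local part as the curve. For these facts see \cite[Chapter II and III.7]{FC}; for the last one, pull back to a complete discrete valuation ring dominating $\Lambda$. Dividing the connected part of its $p$-divisible group by the multiplicative part, we obtain a principally quasi-polarized deformation $\mathcal G$ of a superspecial group of dimension $b$.

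The principal quasi-polarization of a superspecial $p$-divisible group is unique up to isomorphism \cite[6.1]{LO}. So for each component we can fix generators $e_i$ of its local-local Dieudonn\'e module such that $Fe_i=-Ve_i$ and $(e_i,Ve_i)_i$ is a symplectic basis. By \cite{No} and \cite[\S\S1--2]{Oo00}, the universal quasi-polarized deformation is displayed by $Fe=[T]e-Ve$, where $T$ is a symmetric matrix of variables. Thus $\mathcal G$ is given by a symmetric $b\times b$ matrix $T$ with entries in the maximal ideal of $\Lambda$. At a geometric point $x$ where the curve is smooth, the local-local part of the curve has Dieudonn\'e module
\begin{equation}\label{eq:norman}
M\bigl(F+V-[T(x)]\bigr).
\end{equation}

Let $\Phi$ be the Hasse--Witt operator on $H^1(X,\cO_X)=\mathrm{Lie}\Pic^0(X)$. The $e_i$ give a basis of $\Ker\Phi\cong\Coker\Phi$. Let $\omega_1,\dots,\omega_b$ be the dual basis of $(\Image\Phi)^\perp\subset H^0(X,\omega_X)$. Each $\omega_i$ is a regular differential on the component to which $e_i$ belongs, and is zero on the other components.

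\begin{lemma}\label{lem:T}
\begin{enumerate}
\item Let $\xi$ be a tangent vector that smooths no node. For a component $Y$, the diagonal block of $dT(\xi)$ belonging to $Y$ depends only on the induced deformation of $Y$, through a linear map $\theta_Y$ on $H^1(Y,T_Y)$. If $Y$ is a supersingular elliptic curve, then $\theta_Y\neq0$.
\item Let $e_j$ belong to a supersingular elliptic component $E$, and let $Y$ be another component. After choosing local coordinates at the nodes, there are constants $\kappa_\nu\in k^*$ such that, for all $e_i$ belonging to $Y$,
\[
dT_{ij}=\sum_{\nu\in Y\cap E}\kappa_\nu\,\omega_i(\nu)\,ds_\nu .
\]
\item With $e_j$ and $E$ as in \textup{(2)}, suppose that all nodes on $E$ have the same parameter $s_\nu=\epsilon$. Then $\epsilon$ divides $T_{ij}$ for all $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $p$-th power map on $\mathrm{Lie}\,\mathcal G$ has matrix $T$, and on the multiplicative part it is invertible. So $dT(\xi)$ is the first-order variation of $\Phi$, viewed as a map $\Ker\Phi\to\Coker\Phi$. We compute this variation.

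Represent $e_j\in\Ker\Phi$ by a \v Cech cocycle $c$, and write $c^p=\partial f$. Then $\psi_j=df$ is a global section of $\Omega^1_X$. Up to sign, this is the operator $\Psi$ of \cite{Mo22} applied to $e_j$. Modulo torsion, $\psi_j$ is non-zero exactly on the component of $e_j$.

Let $X'$ be the deformation over $k[\tau]/\tau^2$ given by $\xi$, and lift $c$ and $f$ to $\tilde c$ and $\tilde f$. The variation of $\Phi$ on $e_j$ is the cocycle $v$ with $\tilde c^{\,p}-\partial\tilde f=\tau v$. Differentiating gives $v\,d\tau=-\partial(d\tilde f)$ on $X$. Hence $-v$ is the image of $\psi_j$ under the boundary map of
\[
0\to\cO_X\,d\tau\to\Omega^1_{X'/k}|_X\to\Omega^1_X\to0.
\]
Therefore $dT_{ij}(\xi)=\pm\langle\xi,\psi_j\otimes\omega_i\rangle$, for the duality between $\mathrm{Ext}^1(\Omega^1_X,\cO_X)$ and $H^0(\Omega^1_X\otimes\omega_X)$.

This gives (1). In (2), the section $\psi_j\otimes\omega_i$ is supported on $Y\cap E$. At a node $\nu$ it is $\psi_j(\nu)\omega_i(\nu)$ times a generator of the torsion, and the torsion is dual to the smoothing of $\nu$. As $\psi_j$ has no zeros on $E$, we get (2). (This is an analogue of Fay's formula \cite[Chapter III]{Fay} for the period matrix near a nodal curve.)

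For (3), note that modulo $\epsilon$ the component $E$ extends to a smooth subcurve. Restriction of line bundles gives a map from $\mathcal G$ to the $p$-divisible group of its Jacobian, lifting the projection. The polarization splits this map. So modulo $\epsilon$ the deformation is an orthogonal product, and $T$ is block diagonal.
\end{proof}

\section{Elliptic tails}\label{sec:tails}

\subsection{}
An elliptic curve with deformation parameter $\delta$, attached with smoothing parameter $\epsilon$, will contribute through the Hermitian element
\[
\Gamma(\epsilon,\delta)=[\epsilon]\,\bigl([\delta]-F-V\bigr)^{-1}[\epsilon]\in\EE,
\]
which is defined when $\delta$ is a unit. For a level $(j,\ell)$ put
\[
w(j,\ell)=\sum_{h=0}^{\ell+j}p^h+\sum_{h=\ell}^{\ell+j-1}p^h .
\]

\begin{lemma}\label{lem:scale}
Let $\lambda_i=(j,\ell)$ with $i\ge1$, and let $s$ and $\rho$ be variables. The image of
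$\Gamma\bigl(s\rho^{w(j,\ell)},\rho^{1+p^\ell}\bigr)$
in $\DD_i$ is defined over the perfection of $k[s,\rho]$. At $\rho=0$ it has no terms of level $<\lambda_i$, and its coefficient at $p^jF^\ell$ is $[s^{1+p^\ell}]$.
\end{lemma}

\begin{proof}
Expand $([\delta]-F-V)^{-1}=\sum_{q\ge0}\bigl([\delta]^{-1}(F+V)\bigr)^q[\delta]^{-1}$. A word in $F$ and $V$ is a walk $0=h_0,h_1,\dots,h_q$ in $\mathbb Z$, with $F$ a step up and $V$ a step down. Since $\Gamma$ is Hermitian, it is enough to consider walks that end at some $\ell'\ge0$. Such a walk, with $j'$ steps down, contributes
\[
\bigl[\epsilon^{1+p^{\ell'}}\delta^{-(p^{h_0}+\dots+p^{h_q})}\bigr]\,p^{j'}F^{\ell'}.
\]
The sum $p^{h_0}+\dots+p^{h_q}$ is at most $w(j',\ell')$. Equality holds only for the walk that first goes up and then goes down. It therefore suffices to show that the ratio $w(j,\ell)/(1+p^\ell)$ is a strictly increasing function of the level: then all walks of level $\le\lambda_i$ carry a positive power of $\rho$, except the extremal walk of level $\lambda_i$.

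With $\alpha_j=p^j(p+1)-1$ we have
\[
(p-1)\,\frac{w(j,\ell)}{1+p^\ell}=\frac{\alpha_jp^\ell-1}{p^\ell+1}.
\]
For fixed $j$ this increases strictly with $\ell$. It starts at $(\alpha_j-1)/2$ and stays below $\alpha_j$. Finally, $\alpha_j\le(\alpha_{j+1}-1)/2$ because $p\ge2$.
\end{proof}

\subsection{}\label{ss:core}
Let $Y$ be a smooth connected curve whose local-local part is superspecial of dimension $a$, with differentials $\omega_1,\dots,\omega_a$ as in \ref{ss:T}. For $P\in Y$ let $u(P)\in k^a$ be the column $(\omega_\alpha(P))_\alpha$; it is defined up to a non-zero scalar. For any column $u$ put
\[
\mu_\ell(u)=\bigl(u_\alpha u_\beta^{p^\ell}\bigr)_{\alpha,\beta}.
\]
We call $Y$ an \emph{$a$-core} if the matrices $\mu_\ell(u(P))$, for $P\in Y$, span $\Sym_a(k)$ when $\ell=0$ and $\Mat_a(k)$ when $\ell>0$. This does not depend on the choice of basis.

Let $I$ be the disjoint union of sets $I_1,\dots,I_t$, where $I_i$ has $c_i+1$ elements if $c_i>0$ and is empty otherwise. By \eqref{eq:sumc},
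\[
m:=|I|\le6\gamma.
\]
Call a family of columns $(u_x)_{x\in I}$ \emph{good} if, for each level $\lambda_i=(j,\ell)$ with $i\ge 1$ and each subset $I'\subset I_i$ of $c_i$ elements, the homomorphism
\[
k^{I'}\to L_i/L_i',\qquad(\sigma_x)\mapsto\sum_{x\in I'}\sigma_x\,\mu_\ell(u_x)
\]
has finite kernel. It is then surjective. Being good is an open condition, by semicontinuity of the fibre dimension along the zero section.

If $Y$ is an $a$-core and $(P_x)\in Y^I$ is general, then $(u(P_x))$ is good. To see this we may treat one subset $I'$ at a time, as $Y^I$ is irreducible. Choose its points successively. A proper closed subgroup of $L_i$ cannot contain all the lines $k\cdot\mu_\ell(u(P))$, so it meets one of them in a finite set.

\subsection{}\label{ss:hyp}
Consider a family $\cX\to\Spec\Lambda$ as in \ref{ss:T} that satisfies the following conditions.
\begin{enumerate}[label=(\alph*)]
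\item The components of $X$ are an $a$-core $Y$, disjoint supersingular elliptic curves $E_x$ for $x\in I$, and ordinary curves. Each $E_x$ meets $Y$ in a single point $P_x$, and $(u(P_x))$ is good.
\item All nodes on $E_x$ have the same parameter $\epsilon_x$, and the $d\epsilon_x$ are linearly independent.
\item The tangent vectors that smooth no node map onto $\Sym_a(k)\times k^I$ under $\bigl(\theta_Y,(\theta_{E_x})_x\bigr)$.
\item Every node that lies on no $E_x$ is smoothed by a tangent vector on which all $d\epsilon_x$ vanish.
\end{enumerate}

\begin{proposition}\label{prop:key}
Under these conditions there is a geometric point $\Spec K\to\Spec\Lambda$ at which the curve is smooth and has a local-local part $G'$ with $G'[p^N]\cong G[p^N]_K$.
\end{proposition}

\begin{proof}
Write $\epsilon=\diag(\epsilon_x)$. By Lemma~\ref{lem:T}(3),
\[
T=\begin{pmatrix}T_0&u\epsilon\\ \epsilon u^\tr&\diag(\delta_x)+\epsilon y\epsilon\end{pmatrix},
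\]
where $u$ and $y$ are matrices over $\Lambda$, and $y$ is symmetric with zero diagonal. By Lemma~\ref{lem:T}(2), the columns of $u$ at the closed point are non-zero multiples of the $u(P_x)$. By (b) and (c), the $\epsilon_x$, the $\delta_x$ and the entries of $T_0$ on and above the diagonal are part of a coordinate system of $\Lambda$.

For a diagonal Hermitian matrix $\Gamma=\diag(\Gamma_x)$ with $1+\Gamma[y]$ invertible, put
\[
R(\Gamma)=F+V-[T_0]+[u]\,(1+\Gamma[y])^{-1}\Gamma\,[u]^\tr,\qquad
u(\Gamma)=u\,(1+\bar\Gamma y)^{-1},
\]
where the bar denotes reduction modulo $\gm$. If $\Gamma_x=\Gamma(\epsilon_x,\delta_x)$ for all $x$, then $R(\Gamma)$ is the matrix obtained from $F+V-[T]$ by \eqref{eq:schur}. In view of \eqref{eq:norman} and \eqref{eq:determ}, our aim is to move this matrix into $O$.

We will use the identity
\[
(1+\Gamma'[y])^{-1}\Gamma'-(1+\Gamma[y])^{-1}\Gamma=(1+\Gamma'[y])^{-1}(\Gamma'-\Gamma)(1+[y]\Gamma)^{-1}.
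\]
It shows that if $\Gamma'-\Gamma$ has no terms of level $<\lambda_i$, where $i\geq1$, then
\begin{equation}\label{eq:add}
R(\Gamma')=R(\Gamma)+[u(\Gamma)]\,(\Gamma'-\Gamma)\,[u(\Gamma)]^\tr\qquad\text{in }\cH_i .
\end{equation}

For $i=0,\dots,t$ we construct a regular local $k$-algebra $B_i$ of dimension $c_0+\dots+c_i$, and a homomorphism $\Lambda\to B_i$ (not a local one), with the following properties.
\begin{enumerate}
\item For $x\in I_1\cup\dots\cup I_i$ the elements $\epsilon_x$ and $\delta_x$ become units, and we put $\Gamma_x=\Gamma(\epsilon_x,\delta_x)$. For the other $x$ they become zero, and we put $\Gamma_x=0$.
\item The parameters of all nodes that lie on no $E_x$ become units.
\item The matrix $1+\bar\Gamma y$ is invertible, and the columns of $u(\Gamma)$ are good at the closed point.
\item The inverse image of $O_i$ under $R(\Gamma)\colon\Spec B_i^{\mathrm{perf}}\to\cH_i$ is the closed point.
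\end{enumerate}
A geometric point over the closed point of $B_t$ then proves the proposition.

For $B_0$ take the localization of $\Lambda/(\epsilon_x,\delta_x)_{x\in I}$ at the prime generated by the entries of $T_0$. Properties (1), (3) and (4) are clear. By (c) and (d), a node as in (2) is smoothed by a tangent vector to the locus $\epsilon=\delta=T_0=0$. This gives (2).

Suppose that $B_{i-1}$ has been constructed, with matrix $\Gamma$. If $c_i=0$, take $B_i=B_{i-1}$. Otherwise write $\lambda_i=(j,\ell)$ and consider the regular ring
\[
B=B_{i-1}[s_x: x\in I_i][[\rho]].
\]
Write $\Lambda=\Lambda'[[\epsilon_x,\delta_x:x\in I_i]]$, where $\Lambda'$ is the power series ring in the remaining coordinates. Define $\Lambda\to B$ by the given map on $\Lambda'$ and by
\[
\epsilon_x\mapsto s_x\rho^{w(j,\ell)},\qquad\delta_x\mapsto\rho^{1+p^\ell}\qquad(x\in I_i).
\]
Let $\Gamma'$ be obtained from $\Gamma$ by inserting $\Gamma(\epsilon_x,\delta_x)$ for $x\in I_i$. By Lemma~\ref{lem:scale}, $R(\Gamma')$ defines a morphism $\Spec B^{\mathrm{perf}}\to\cH_i$. By the same lemma and \eqref{eq:add}, on the locus $\rho=0$ we have $u(\Gamma')=u(\Gamma)$ and
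\begin{equation}\label{eq:limit}
R(\Gamma')-R(\Gamma)=\sum_{x\in I_i}s_x^{1+p^\ell}\,\mu_\ell\bigl(u(\Gamma)_x\bigr)\ \in L_i .
\end{equation}

Let $Z\subset\Spec B$ be the inverse image of $O_i$. By (4), the set $Z\cap\{\rho=0\}$ lies over the closed point of $B_{i-1}$. In that fibre it is given by the condition that \eqref{eq:limit} lies in a certain coset of $L_i'$. By (3) it is therefore a non-empty curve, and it has only finitely many points with some $s_x=0$. Let $\mathfrak p$ be a generic point of this curve.

The ring $B_{\mathfrak p}$ has dimension $c_0+\dots+c_i+1$. In its spectrum, $Z$ is the zero set of $c_0+\dots+c_i$ functions, by \ref{ss:levels}, and $Z$ meets $\{\rho=0\}$ only in the closed point. So $Z$ has dimension one there. Let $\mathfrak q\subset\mathfrak p$ be a generic point of $Z$, and put $B_i=B_{\mathfrak q}$. This ring has the required dimension and satisfies (4). Neither $\rho$ nor any $s_x$ lies in $\mathfrak q$, which gives (1). Conditions (2) and (3) are open and hold at $\mathfrak p$, so they hold at $\mathfrak q$.
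\end{proof}

\section{Curves on a surface}\label{sec:surface}

\subsection{}\label{ss:surface}
Let $S$ be a smooth connected surface in a projective space, and assume that its general hyperplane section is an ordinary curve. Examples are $\PP^2$ and, by \cite{Il}, a general complete intersection surface of any multidegree. Let $V_e\subset H^0(S,\cO_S(e))$ be the space of restrictions of forms of degree $e$. By Noether normalization, $\dim V_e\ge(e+1)(e+2)/2$.

A union of $e$ general hyperplane sections is a nodal curve with bijective Hasse--Witt operator. Hence a general element of $V_e$ defines an ordinary curve, for every $e\ge1$.

\subsection{}\label{ss:blowup}
We recall how to replace a multiple point by a plane curve. Let $f_0\in V_d$ define a curve $X_0$ with ordinary multiple points $P_x$ of multiplicities $n_x$, and with only nodes elsewhere. Let $\gm_x$ be the maximal ideal of $\cO_{S,P_x}$. We assume that
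\[
V_d\to\bigoplus_x\cO_{S,P_x}/\gm_x^{n_x}
\]
is surjective, and that its kernel $V'$ contains an element that vanishes at none of the nodes. Choose local coordinates $z_1,z_2$ at each $P_x$, and a linear section $q\mapsto\tilde q$ of this surjection. Consider
\[
f=f_0+v+\sum_x\sum_{j<n_x}\epsilon_x^{\,n_x-j}\,\tilde q_{x,j}.
\]
Here $v\in V'$, the $\epsilon_x$ are scalars, and $q_{x,j}$ is a form of degree $j$ in the coordinates at $P_x$. Let $\mathcal B$ be the affine space with coordinates $(v,\epsilon,q)$.

The function $f$ has multiplicity $n_x$ along $\{P_x\}\times\{\epsilon_x=0\}\subset S\times\mathcal B$. Blow up these disjoint subvarieties, and let $\cX$ be the strict transform of $\{f=0\}$. Where all $\epsilon_x\ne0$, its fibres are the curves $f=0$ on $S$. Its fibre over a point $(0,0,q)$ consists of the strict transform of $X_0$ in the blow-up of $S$, together with the plane curves
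\[
D_x:\quad q_{x,n_x}(z_1,z_2)+\sum_{j<n_x}z_0^{\,n_x-j}q_{x,j}(z_1,z_2)=0 .
\]
Here $q_{x,n_x}$ is the leading form of $f_0$ at $P_x$. The curve $D_x$ is attached at its $n_x$ distinct points on the line $z_0=0$, and it can be any curve of degree $n_x$ that cuts out these points.

If the $D_x$ are nodal, then $\cX$ is a flat family of nodal curves near $(0,0,q)$, being a relative Cartier divisor. In the blow-up we have $\epsilon_x=z\,\epsilon_x'$, where $z$ is a coordinate along a given branch of $X_0$. So the nodes at which $D_x$ is attached have parameter $\epsilon_x$. A general $v$-direction smooths the nodes of $X_0$. The $q$-directions deform only the curves $D_x$.

We will also use that the modulus of a smooth cubic can be changed to first order while its intersection with a transversal line stays fixed. Indeed, every deformation of a cubic is a plane one, and the three points can be moved back by a projective transformation preserving the line.

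\begin{proposition}\label{prop:core}
Let $e\ge3a$. Over an algebraically closed extension of $k$ there is an $a$-core $Y\subset S$, defined by an element of $V_e$, such that the deformations of $Y$ given by $V_e$ map onto $\Sym_a$ under $\theta_Y$.
\end{proposition}

\begin{proof}
Let $X_0$ be the union of $3a$ general hyperplane sections through a general point $P$, and of $e-3a$ further general hyperplane sections. Its components are smooth and ordinary, and the assumptions of \ref{ss:blowup} hold. For the plane curve $D$ take a union of supersingular cubics $E_1,\dots,E_a$ in general position. This is possible because the $3a$ points on the line $z_0=0$ are general. Complete $\mathcal B$ at the corresponding point, and let $T$ be the $a\times a$ matrix of \ref{ss:T}.

Moving the cubics separately changes the diagonal entries of $T$ arbitrarily, to first order, and smooths no node. Next let $\alpha\ne\beta$. Add to the equation of $D$ the product of $z_0$, a quintic, and the equations of the cubics other than $E_\alpha$ and $E_\beta$. This smooths only nodes in $E_\alpha\cap E_\beta$. It smooths these nine nodes independently, because they impose independent conditions on quintics. By Lemma~\ref{lem:T}(2), $dT_{\alpha\beta}$ is a combination of the nine $ds_\nu$ with non-zero coefficients.

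It follows that $dT$ is surjective, already on the $q$-directions. It also follows that every node is smoothed by a vector in $\Ker(dT)$. For a node of $D$, cancel its contribution against another of the nine, and correct the diagonal. For any other node, take a vector that smooths it and correct it by a $q$-direction.

So the locus $T=0$ is formally smooth, and it contains an arc $\Spec k[[\tau]]$ whose tangent vector smooths all nodes. Let $Y$ be the geometric generic fibre over this arc. It is a smooth curve on $S$, and its local-local part is superspecial of dimension $a$.

The linearized Hasse--Witt operator has corank $a$ at both points of the arc. So its kernel and cokernel are free over $k[[\tau]]$ and commute with specialization. The variation of $\Phi$ in the directions of $\mathcal B$ is then a map of free $k[[\tau]]$-modules. It has rank $a(a+1)/2$ at $\tau=0$, hence at least this rank generically. This proves the assertion about $\theta_Y$.

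Likewise, the invariant differentials of the $E_\alpha$ extend to a basis $\omega_1,\dots,\omega_a$ of $(\Image\Phi)^\perp$ over $k[[\tau]]$. Near a point of $E_\alpha\cap E_\beta$ the family is $xy=\tau$, with $x$ a coordinate on $E_\alpha$. Write $\omega_i=h_i\,dx/x$. Modulo $(x,y)^2$ we have $h_\alpha\equiv cx$ and $h_\beta\equiv c'y$ with $c,c'\in k^*$, while the other $h_i$ vanish. For $z\in k^*$, let $P_z$ be the point $(x,y)=(z\tau^{1/2},z^{-1}\tau^{1/2})$ of $Y$. Then $\tau^{-1/2}u(P_z)$ is integral. Its reduction $u_z$ has entries $cz$ and $c'z^{-1}$ in positions $\alpha$ and $\beta$, and zeros elsewhere.

For $\ell>0$ the four non-zero entries of $\mu_\ell(u_z)$ involve the four distinct powers $z^{\pm1\pm p^\ell}$. For $\ell=0$ we get the three powers $z^2,1,z^{-2}$. Letting $z$, $\alpha$ and $\beta$ vary, we see that these matrices span $\Mat_a(k)$, respectively $\Sym_a(k)$. So $Y$ is an $a$-core. (For $a=1$ the spanning condition is trivial.)
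\end{proof}

We can now put the pieces together.

\begin{theorem}\label{thm:main}
Let $S$ be as in \textup{\ref{ss:surface}}. Let $G$ be a principally quasi-polarized local-local $p$-divisible group over $k$ of $a$-number $a$, let $1\le N\le\infty$, and put $\gamma=\gamma_N(G)$. Let $e\geq0$ be an integer with
\[
e+1\ge3a\qquad\text{and}\qquad\dim V_e\ge7\gamma .
\]
Then for every $d\ge3e+5$ there is a smooth curve on $S$, cut out by a form of degree $d$, whose local-local part $G'$ satisfies $G'[p^N]\cong G[p^N]$. In particular, such a curve exists for all $d\ge12\sqrt\gamma+5$.
\end{theorem}

\begin{proof}
The case $G=0$ is in \ref{ss:surface}. We may assume that $N$ is finite, because $G$ is determined by $G[p^N]$ for large $N$, see \cite{GV}. The curves we are looking for form a constructible subset of $V_d$ defined over $k$. So we are free to enlarge $k$.

Let $Y$ be an $a$-core as in Proposition~\ref{prop:core}, defined by $f_Y\in V_{e+1}$. Choose general points $P_x\in Y$ for $x\in I$. Then $(u(P_x))$ is good. We have
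\[
m+a(a+1)/2\le7\gamma\le\dim V_e<\dim V_{e+1}.
\]
The space $V_e$ restricts injectively to $Y$, so the $P_x$ impose independent conditions on it. The kernel of $V_{e+1}\to\Sym_a(k)$ restricts to a space of dimension at least $m$ on $Y$, so the $P_x$ impose independent conditions on this kernel as well. Equivalently:
\begin{equation}\label{eq:onto}
\text{the elements of $V_{e+1}$ that vanish at all $P_x$ still map onto $\Sym_a(k)$.}
\end{equation}

Since the $P_x$ impose independent conditions in degree $e$, their ideal is generated in degrees $\le e+1$. So the forms of degree $e+2$ through them embed the blow-up of $S$ at these points. Let $C'$ and $C''$ be defined by two general such forms. By Bertini's theorem they are smooth, and $Y\cup C'\cup C''$ has ordinary triple points at the $P_x$ and only nodes elsewhere.

Moreover, $C'$ and $C''$ are ordinary. Indeed, consider the pairs formed by a general tuple $(P_x)\in Y^I$ and an element of $V_{e+2}$ vanishing on it. They form an irreducible variety of dimension $\dim V_{e+2}$. Its projection to $V_{e+2}$ is generically finite, hence dominant.

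Add $d-3e-5$ general hyperplane sections, to obtain a curve $X_0$ with equation $f_0=f_Yf'\in V_d$. The assumptions of \ref{ss:blowup} hold. For the first, take a form of degree $e$ that vanishes at all the points but one, and multiply its cube by arbitrary forms of degree $d-3e\ge2$. For the second, multiply the cube of a general form of degree $e+1$ through the points by a general form.

For each $D_x$ take a supersingular cubic $E_x$, and complete $\mathcal B$ at the corresponding point. Conditions (a), (b) and (d) of \ref{ss:hyp} hold by construction. For (c), the $q$-directions move the $E_x$ independently and leave $Y$ fixed. The directions $v=hf'$, with $h\in V_{e+1}$ vanishing at the $P_x$, move $Y$ and smooth no node. By \eqref{eq:onto} they map onto $\Sym_a(k)$. Proposition~\ref{prop:key} now gives the required curve.

For the last assertion take $e=\lfloor\sqrt{14\gamma}\rfloor$ and use \eqref{eq:a2}.
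\end{proof}

Taking for $S$ a general complete intersection surface, we see that $G[p^N]$ occurs, up to an ordinary factor, for a smooth complete intersection curve of any multidegree in which one degree is at least $12\sqrt\gamma+5$. For $S=\PP^2$ we get the first assertion of the theorem in the introduction, since ordinary factors do not change $\gamma_N$.

\subsection{}\label{ss:compare}
To deduce statements (1)--(3) of that theorem, we compare $\gamma_N(A)$ with codimensions in $\cA_g$.

An Ekedahl--Oort type corresponds to a symmetric Young diagram in a $g\times g$ square. Let $n_1$ be its number of boxes, and $n_2$ the number of boxes on or above the diagonal. These are the lengths of the minimal coset representative in the Weyl groups of $\mathrm{GL}_{2g}$ and $\mathrm{Sp}_{2g}$. By \cite{Mo04} we have $\gamma_1=g^2-n_1$, and the stratum has codimension $g(g+1)/2-n_2$. Since $n_1\ge2n_2-g$, the number $\gamma_1$ is at most twice the codimension.

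Next let $\frac12\pm x_i$ be the slopes of $A$, with $\frac12\ge x_1\ge\dots\ge x_g\ge0$. The central leaf \cite{Oo04} through $A$ has dimension $c=\sum_{i<j}2x_i+\sum_i2x_i$, see \cite{Ha}. By Traverso's formula \cite{Va}, $\gamma_\infty$ is $g^2$ minus the sum of the distances between all pairs of slopes. Thus
\[
\gamma_\infty=g^2-2c+\sum_i2x_i\ \le\ g(g+1)-2c,
\]
which is twice the codimension of the leaf.

Finally, in the notation of \cite{Ha}, the leaf has codimension $\langle2\rho,\mu-\nu\rangle$ and the Newton stratum has codimension $\langle\rho,\mu-\nu\rangle+\frac12\mathrm{def}$, with $\mathrm{def}\ge0$. So $\gamma_\infty$ is at most four times the codimension of the Newton stratum.

In each of the three cases we find $\gamma_N\le(d-5)^2/150$, which implies $d\ge12\sqrt{\gamma_N}+5$. This completes the proof of the theorem in the introduction.

\begin{corollary}\label{cor:Mg}
Let $A$ be a principally polarized abelian variety of any dimension $g\geq2$, and let $1\le N\le\infty$. If $\gamma_N(A)\le g/11$, then there is a smooth curve of genus $g$ with $J[p^N]\cong A[p^N]$. In particular, the $p$-divisible group of every central leaf of codimension at most $g/22$ is that of a Jacobian.
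\end{corollary}

\begin{proof}
We may assume that $A$ is not ordinary and that $N$ is finite, and we may enlarge $k$. Proposition~\ref{prop:core} gives a plane $a$-core $Y$ of degree $3a$. Its genus is at most $9a^2/2\le5\gamma$. Attach $m\le6\gamma$ supersingular elliptic curves at general points, and enough ordinary elliptic curves to reach genus $g$. The universal deformation of this stable curve satisfies the conditions of \ref{ss:hyp}. Now apply Proposition~\ref{prop:key}, and \ref{ss:compare} for the last assertion.
\end{proof}

\begin{remark}\label{rem:sharp}
In no characteristic can $12\sqrt\gamma$ be replaced by a function of smaller order. A supersingular $p$-divisible group of dimension $n$ has $\gamma_\infty=n^2$. The locus in its deformation space where it stays geometrically constant has dimension $n^2-\gamma_\infty=0$, see \cite{Va}. So it occurs at only finitely many points of the supersingular locus of $\cA_n$, which has dimension $\lfloor n^2/4\rfloor$ by \cite{LO}. The relation ``having isomorphic local-local parts'' between plane curves of degree $d$ and points of this locus is constructible. If all these groups occur in degree $d$, it follows that $d(d+3)/2\ge\lfloor\gamma_\infty/4\rfloor$.

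For $p=2$ there is even an Ekedahl--Oort type of codimension $g$ that is missed. Let $C$ be a smooth plane curve of odd degree $d\ge5$ and of $2$-rank zero. Its only theta characteristic is $\cO_C((d-3)/2)$. This must be the class of $\frac12\mathrm{div}(dx)$, whose sections correspond to the exact regular differentials. So $C$ has $a$-number $(d^2-1)/8>1$, and the type with $2$-rank $0$ and $a$-number $1$ does not occur.
\end{remark}

\end{document}
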